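\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title{Khovanov homology is not part of a finite-dimensional TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jacobsson proved that Khovanov homology is, up to sign, a functor on cobordisms between links in 3--space. It has long been hoped that this functor is the restriction of a topological field theory, defined for links in all closed 3--manifolds and for surfaces in all 4--dimensional cobordisms. We prove that in characteristic zero no such theory has finite-dimensional state spaces, not even degree by degree. Every extension assigns an infinite-dimensional space to the 3--torus with the empty link, and for a bigraded extension this happens in a single bidegree. The obstruction lies in Jacobsson's monodromy groups: one and the same Dehn twist acts on the homology of torus links with arbitrarily large Jordan blocks.
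\end{abstract}

\subjclass[2020]{57K18; 57R56, 57K45}
\keywords{Khovanov homology, link cobordism, monodromy, topological quantum field theory}
\maketitle


\section{Introduction}

Khovanov \cite{K1} lifted the Jones polynomial to a bigraded homology theory $\Kh(L)$, and attached a linear map to every movie of a surface in $\R^3\times[0,1]$. Jacobsson \cite{J} proved that, up to sign, this map depends only on the isotopy class of the surface relative to its boundary. He also found that the boundary does have to be held fixed. A loop of links can act non-trivially on homology, and these actions form the \emph{monodromy group} of the link (see \cite{CFNT} for a recent study). Later work removed the sign \cite{CMW,Bl,Sa} and replaced $\R^3$ by $S^3$ \cite{MWW}.

Behind this work lies the proposal of Crane and Frenkel \cite{CF} that categorification should produce four-dimensional topological field theories. One is led to ask whether Khovanov homology is the restriction to $S^3$ of a functor defined for links in all closed 3--manifolds, and for surfaces in all cobordisms between them. Floer theory suggests that it should be. Khovanov homology abuts to singular instanton homology \cite{KM}, which is such a functor once base points are chosen, and which has finite-dimensional values. Like Floer theory, Khovanov's maps detect exotic surfaces and exotic 4--manifolds \cite{HS,RW}.

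There are partial extensions. Rozansky \cite{Ro} and Willis \cite{Wi} defined a homology for links in connected sums of copies of $S^1\times S^2$. It is finite-dimensional in each degree, and functorial for a restricted class of cobordisms \cite{RSWWZ}. The skein lasagna modules of \cite{MWW} assign vector spaces to 4--manifolds. These can be infinite-dimensional in a single degree \cite{MaWW}, but that is a statement about one particular construction. On the negative side, Reutter \cite{Re} showed that semisimple field theories cannot detect exotic smooth structures.

We show that a finite-dimensional extension is impossible, whatever the method of construction.

\begin{theorem*}[Theorem \ref{main}, Section \ref{torus}]
Let $Z$ be a functor from the cobordism category of closed connected oriented 3--manifolds containing links to vector spaces over a field of characteristic zero. Suppose that $Z$ agrees with Khovanov homology on links in $S^3$, and up to non-zero scalars on link cobordisms in $\R^3\times[0,1]$. Then $Z(T^3,\emptyset)$ is infinite-dimensional. If $Z$ is bigraded, then $Z(T^3,\emptyset)$ is infinite-dimensional in a single bidegree.
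\end{theorem*}

No monoidal structure, duality or skein sequence is assumed. The same conclusion holds for $S^1\times\Sigma_g$ with $g\geq1$, and for some hyperbolic 3--manifolds. We also find that Khovanov's maps obey no universal linear formula for surgery on a torus, in contrast with the Seiberg--Witten invariants (Section \ref{further}).

The theorem comes from a computation of monodromy. Place half of the components of the torus link $T(4k,2km)$, with $m$ odd, on each side of a Heegaard torus, and twist along that torus. For large $m$ the twist acts on homology with a Jordan block of size at least $k+1$ (Theorem \ref{jordan}). In four dimensions the twist is a regluing of $T^2\times D^2$ which does not depend on $k$. All of these Jordan blocks must therefore be accommodated by the single space $Z(T^3,\emptyset)$.

Several ideas in the proof are borrowed. Measuring a state space by the rank of a gluing pairing goes back to the universal construction of \cite{BHMV}. The Temperley--Lieb action on the homology of cables, and Lemma \ref{swap}, are due to Grigsby, Licata and Wehrli \cite{GLW}; Ren and Zhan \cite{RZ} recently used them to show that Khovanov's maps do not detect rim surgery. The relation between many full twists and Hochschild homology is Rozansky's \cite{Ro}. The two annuli bounded by a $(4,6)$ torus link, which are the simplest of our surfaces, underlie the examples of \cite{HKMPS}.

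Sections \ref{kh} and \ref{lc} fix notation and introduce the surfaces we use. Section \ref{ext} states the result on monodromy and deduces the main theorem from it. The result on monodromy is proved in Section \ref{proof}. Section \ref{further} gives further consequences and says which cases remain open.


\section{Khovanov homology}
\label{kh}

Coefficients are in a field $\K$ of characteristic zero. All complexes and cobordism maps are obtained by extension of scalars from $\Z$.

\subsection{Complexes of tangles}
\label{tangles}

Let $A=\K[x]/(x^2)$, with $1$ in quantum degree $1$ and $x$ in quantum degree $-1$. Khovanov's functor $\F$ sends a union of $c$ circles to $A^{\otimes c}$. A \emph{flat tangle} is a tangle diagram without crossings. Its \emph{width} is the number of arcs which run from the bottom to the top.

For a tangle diagram $Y$ let $\br{Y}$ be Bar-Natan's complex of flat tangles \cite{BN}. It is compatible with gluing, and its homotopy type is an isotopy invariant up to a shift in degrees. For a link diagram the homology of $\F\br{Y}$ is Khovanov homology, up to a shift determined by the orientation.

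We put the $0$--smoothing and the $1$--smoothing of a crossing in homological degrees $-\frac12$ and $\frac12$. The $0$--smoothing of a positive braid generator is the identity tangle. With this convention the second and third Reidemeister moves cause no homological shift, while adding a positive or negative curl shifts by $-\frac12$ or $\frac12$ respectively.

\subsection{Arc algebras}
\label{arc}

We recall some facts from \cite{K2}. For a crossingless matching $b$ of $2n$ points, let $\bar b$ be its reflection. The arc algebra is
\[
H=\bigoplus_{b,c}\F(\bar c\,b),
\]
with the quantum degree lowered by $n$. It lies in degrees $\leq0$, and its degree zero part is spanned by orthogonal idempotents $1_b$.

A flat $(2n,2n)$--tangle $t$ defines a bimodule $M(t)$ with $1_cM(t)1_b=\F(\bar c\,t\,b)$. Let $\hat t$ be the closure of $t$. The $n$ saddles which join $b$ to $\bar b$ give a map
\begin{equation}
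\label{saddles}
\bigoplus_b\F(\bar b\,t\,b)\longrightarrow\F(\hat t\,),
\end{equation}
which commutes with cobordisms of $t$. For a bimodule $M$ write $M_\natural=M/[H,M]$.

If $t$ has width zero, then apart from closed circles it is of the form $b\,\bar c$, and $M(b\,\bar c)=H1_b\otimes1_cH$ up to a shift. In this case $M(t)$ is therefore a projective bimodule, and \eqref{saddles} induces an isomorphism $M(t)_\natural\cong\F(\hat t\,)$.


\section{Link cobordisms}
\label{lc}

\subsection{Induced maps and monodromy}
\label{maps}

We use the following three results.

\begin{enumerate}
\item[(C1)] An orientable link cobordism $\Sigma\subset\R^3\times[0,1]$ induces a map $\Kh(\Sigma)$ which, up to sign, is invariant under isotopy relative to the boundary \cite{J,K3,BN}. Orientations affect only the grading.
\item[(C2)] For oriented cobordisms the signs can be chosen so that isotopy invariance and compatibility with composition hold exactly \cite{Sa}; see also \cite{CMW,Bl}. We fix such a choice.
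\item[(C3)] All oriented tori which bound solid tori in $\R^4$ are isotopic \cite{HK}. They therefore induce one and the same number, which is $2\eta$ for a sign $\eta=\pm1$.
\end{enumerate}

A cobordism $S$ from the empty link to $L$ gives a vector $[S]=\Kh(S)(1)\in\Kh(L)$. A loop $\gamma$ of links based at $L$ traces out a cobordism from $L$ to itself. We denote the induced automorphism, which is defined up to sign, by $\gamma_*$.

\subsection{Cobordisms between torus links}
\label{torlinks}

Fix $k\geq1$ and an odd integer $m>0$, and put $n=2k$. Regard $S^3$ as the unit sphere in $\C^2$, and $\R^3$ as the complement of the point $(0,1)$. The circle acts by
\[
(z,w)\mapsto(e^{2i\theta}z,\,e^{im\theta}w).
\]
The action is free where $zw\neq0$. The orbit space of this region is an open annulus $\mathbb A$, with coordinates $|w|$ and $\arg(w^2/z^m)$. Let $\pi$ be the projection to $\mathbb A$. It sends the torus $T=\{|z|=|w|\}$ to the core circle $C$ of $\mathbb A$.

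Choose equally spaced points $p_1,\dots,p_n$ in this order on $C$, and put
\[
L=\pi^{-1}\{p_1,\dots,p_n\}.
\]
This is the torus link $T(2n,mn)=T(4k,2km)$. We orient its $n$ components alternately along and against the orbits.

A flat tangle on the cylinder $C\times[0,1]$ has a preimage in $T\times[0,1]$, which is a link cobordism made of annuli and tori. We need two kinds of such tangles.

\begin{definition}
An \emph{annular matching} is an isotopy class of $k$ disjoint arcs in $C\times[0,1]$ whose ends are the points $(p_i,1)$. For an annular matching $a$, let $S_a$ be its preimage and put $v_a=[S_a]\in\Kh(L)$.

For $i\in\Z/n$, let $e_i$ be the flat tangle with a cap and a cup along the interval from $p_i$ to $p_{i+1}$, and with vertical arcs at the other points. We also write $e_i$ for the endomorphism of $\Kh(L)$ induced by its preimage.
\end{definition}

Every cup and cap joins points whose indices have opposite parity, so these cobordisms are oriented compatibly with $L$.

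Stacking $e_i$ on $a$ gives an annular matching $a'$ together with $c$ closed curves, where $c$ is $0$ or $1$. The torus over a closed curve can be pushed off $T\times[0,1]$ in the normal direction, and then moved to a time before the rest of the surface. It bounds a solid torus in $\R^4$, whether the curve is contractible or essential. By (C2) and (C3),
\begin{equation}
\label{tl}
e_iv_a=(2\eta)^c\,v_{a'}.
\end{equation}
In particular the span $W$ of the vectors $v_a$ is invariant under every $e_i$.


\section{The extension problem}
\label{ext}

\subsection{Extensions}

Let $\mathrm{Cob}$ be the following category. An object is a closed connected oriented 3--manifold together with an oriented link in it, possibly empty. A morphism is a smooth connected oriented cobordism containing an oriented link cobordism, taken up to diffeomorphism relative to the boundary.

\begin{definition}
An \emph{extension of Khovanov homology} is a functor $Z$ from $\mathrm{Cob}$ to $\K$--vector spaces, together with isomorphisms $Z(S^3,L)\cong\Kh(L)$, such that $Z(S^3\times[0,1],\Sigma)$ is a non-zero multiple of $\Kh(\Sigma)$ for every link cobordism $\Sigma\subset\R^3\times[0,1]$.

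The extension is \emph{bigraded} if all its spaces are bigraded, all its maps are homogeneous, and these isomorphisms preserve the bigrading.
\end{definition}

\subsection{Monodromy with large Jordan blocks}
\label{omega}

A loop of configurations of $n$ points in $\mathbb A$ lifts to a loop of links. Let $\omega$ be the following loop, based at $L$. Move $p_1,\dots,p_k$ radially to the side $|w|<|z|$ of $C$, and move $p_{k+1},\dots,p_n$ to the other side. Carry the first group twice around $\mathbb A$ in the positive direction, and the second group twice around in the negative direction. Then move all the points back to $C$.

The middle stage is realized by rotating the coordinate $w$ through $2\pi$ on one side of $T$ and through $-2\pi$ on the other. So, up to a rigid rotation, $\omega$ is the square of the meridional Dehn twist along $T$.

\begin{theorem}
\label{jordan}
Let $k\geq1$, and let $m$ be odd and sufficiently large. There is an annular matching $a$ such that any $k+1$ of the vectors
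\[
\omega_*^{\,j}\,v_a\in\Kh(T(4k,2km)),\qquad j\in\Z,
\]
are linearly independent. Moreover, $\omega_*$ has a Jordan block of size at least $k+1$.
\end{theorem}

This is proved in Section \ref{proof}.

\subsection{The state space of the 3--torus}
\label{torus}

\begin{theorem}
\label{main}
There are cobordisms $A_j\colon(S^3,\emptyset)\to(T^3,\emptyset)$, $j\in\Z$, each a punctured $T^2\times D^2$ containing no surface, with the following property. For every extension $Z$ of Khovanov homology, the vectors $u_j=Z(A_j)(1)$ in $Z(T^3,\emptyset)$ are linearly independent. If $Z$ is bigraded, they all have the same bidegree.
\end{theorem}

\begin{proof}
Let $D$ be the 4--ball obtained from $S^3\times[0,4]$ by capping off $S^3\times\{0\}$. Put
\[
U=\{\tfrac14\leq|w|^2\leq\tfrac34\}\subset S^3,\qquad N=U\times[2,3]\subset D.
\]
Then $N\cong T^2\times D^2$. We round its corners invariantly under rotation of $w$, and identify $\partial N$ with $T^3$.

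Choose a smooth function $f\colon[2,3]\to[0,1]$ which is $0$ near $2$ and $1$ near $3$. Define a diffeomorphism $\Psi_j$ of $D\setminus\interior N$ as follows. For $2\leq t\leq3$ set
\[
\Psi_j(z,w,t)=(z,\,e^{\pm2\pi ijf(t)}w,\,t),
\]
with the plus sign where $|w|<|z|$ and the minus sign where $|w|>|z|$. Elsewhere let $\Psi_j$ be the identity. Remove an open ball from the interior of $N$, and let $A_j$ be the resulting cobordism from $S^3$ to $T^3$, with its outgoing boundary parametrized by $\Psi_j|_{\partial N}$. Nothing so far depends on $k$ or $m$.

Now let $j_0,\dots,j_k$ be distinct integers, with $k\geq 1$, and choose $m$ and $a$ as in Theorem \ref{jordan}. Let $L'$ be the link reached after the first stage of $\omega$. We may assume that it is disjoint from $U$. Let $\Sigma\subset D$ be the surface which consists of $S_a$ followed by this first stage during $0\leq t\leq1$, and of $L'\times[1,4]$ afterwards. Consider the cobordism
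\[
B=(D\setminus\interior N,\ \Sigma)\colon(T^3,\emptyset)\to(S^3,L').
\]
The identity on $A_j$ and the map $\Psi_j$ on $B$ fit together to a diffeomorphism from $B\circ A_j$ to the pair $(D\setminus\text{ball},\ \Psi_j(\Sigma))$. Any two oriented balls in the complement of a surface in $D$ are isotopic, so we may take the missing ball to be the cap. Thus, as morphisms of $\mathrm{Cob}$,
\[
B\circ A_j=(S^3\times[0,4],\ \Psi_j(\Sigma)).
\]
The surface $\Psi_j(\Sigma)$ is $S_a$, followed by the first stage of $\omega$, followed by $j$ times its middle stage. Identify $\Kh(L')$ with $\Kh(L)$ by the first stage. We obtain
\begin{equation}
\label{pairing}
Z(B)\,u_j=c_j\,\omega_*^{\,j}v_a,\qquad c_j\neq0.
\end{equation}
By Theorem \ref{jordan}, the vectors $u_{j_0},\dots,u_{j_k}$ are linearly independent. As $k$ was arbitrary, so are all the $u_j$.

Each $\Psi_j(\Sigma)$ has Euler characteristic zero, so the right side of \eqref{pairing} is a non-zero vector of bidegree $(0,0)$. If $Z$ is bigraded, then $Z(B)$ and the $u_j$ are homogeneous, and hence the bidegree of $u_j$ does not depend on $j$.
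\end{proof}

\begin{remark}
The hypotheses can be weakened without changing the proof. It is enough that $Z$ respect composition up to non-zero scalars. It is also enough that Khovanov homology be a subquotient of the restriction of $Z$ to links in $S^3$. In that case one replaces $1$ by a lift of $1\in\Kh(\emptyset)$.
\end{remark}


\section{Proof of Theorem \ref{jordan}}
\label{proof}

There are three lemmas. The first gives a basis of $W$, the second expresses the monodromy through the operators $e_i$, and the third maps $W$ to a representation in which the Jordan block can be seen. Since all maps are defined over $\Z$, we may take $\K=\C$.

\begin{lemma}[Independence of the annuli]
\label{basis}
For fixed $k$ and all sufficiently large odd $m$, the vectors $v_a$ are linearly independent.
\end{lemma}

\begin{proof}
\textbf{Many full twists.}
We first show that the terms of positive width in a long twist drift to low homological degree. This is due to Rozansky \cite{Ro} (see also \cite{Wi}), and we include a short argument.

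Let $\Theta_l$ be the positive full twist on $2l$ strands, with a positive curl added to each strand. This is the twist of a ribbon, so it commutes with cups and caps up to framed isotopy. After removing the curls, $\br{\Theta_l}$ has one term equal to the identity tangle, in homological degree $-l(2l-1)-l=-2l^2$. All its other terms have width less than $2l$.

For a flat $(2n,2n)$--tangle $t$ and $\mu\geq0$, consider those $d$ for which $\br{\Theta_n^\mu t}$ is homotopy equivalent to a bounded complex with no term of positive width in degree greater than $d$. Take their infimum, and let $h_\mu(l)$ be its maximum over all $t$ of width $2l$. Then $h_\mu(0)=-\infty$.

If $t$ has width $2l$, factor it as $t_1t_2$ through $2l$ points. Then $\br{\Theta_nt}\simeq\br{t_1\Theta_lt_2}$. Hence $\br{\Theta_n^\mu t}$ is an iterated cone of $\br{\Theta_n^{\mu-1}t}$, shifted by $-2l^2$, and of complexes $\br{\Theta_n^{\mu-1}t'}$ with $t'$ of smaller width, shifted by at most a constant $\kappa=\kappa(n)$. So
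\[
h_\mu(l)\leq\max\Bigl(h_{\mu-1}(l)-2l^2,\ \ \kappa+\max_{l'<l}h_{\mu-1}(l')\Bigr).
\]
By induction on $l$, it follows that $h_\mu(l)\to-\infty$ as $\mu\to\infty$.

\textbf{The highest homology group.}
Each meridian disc of the solid torus $V=\{|w|\leq|z|\}$ meets $L$ in $2n$ equally spaced points on its boundary. Let $\delta$ be the positive braid which rotates these points by one step. In a diagram it carries one strand across all the others. The link $L$ is the closure of $Y=\delta^{mn}$.

For every crossingless matching $b$, the tangle $\delta b$ is the matching $b$ rotated by one step, with one negative curl. Let $r$ denote rotation by $n$ steps. Since $m$ is odd, we can shift $\br{Y}$ so that
\begin{equation}
\label{rot}
\br{Yb}\simeq\br{r(b)}\quad\text{for all }b,
\end{equation}
with no shift in either grading. Write $m=2\mu+1$. With this normalization, $\br{Y}$ is homotopy equivalent to $\br{\delta^n\Theta_n^\mu}$ with a homological shift that is independent of $\mu$. For large $m$, therefore, $\br{Y}$ is homotopy equivalent to a bounded complex $F$ all of whose terms in degrees $\geq-1$ have width zero.

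By \eqref{rot}, the complex of bimodules $M(F)$ has homology only in degree zero. This homology is a bimodule $Q$ with
\[
1_c\,Q\,1_b\cong\F(\bar c\;r(b)).
\]
The terms of $M(F)$ in degrees $\geq-1$ are projective. So $M(F)$ is the direct sum of a contractible complex and a complex in degrees $\leq0$. The functor $(-)_\natural$ is right exact, and hence $H^0(M(F)_\natural)=Q_\natural$. By Section \ref{arc}, $M(F)_\natural$ agrees in degrees $\geq-1$ with $\F(\hat F)$, which computes $\Kh(L)$. We conclude that $Q_\natural$ is one of the homology groups of $L$. Under this identification the saddle map $\Kh(\bar b\,Y\,b)\to\Kh(L)$ is the projection $1_bQ1_b\to Q_\natural$.

The diagram $\bar c\;r(b)$ has at most $n$ circles, with equality only if $c=r(b)$. So the highest quantum degree of $Q$ is $n$, and that degree has a basis of vectors $q_b\in1_{r(b)}Q1_b$, one for each $b$. Only the idempotents of $H$ contribute to $[H,Q]$ in this degree. Their commutators span exactly those $q_b$ for which $r(b)\neq b$. It follows that the vectors $q_b$ with $r(b)=b$ have linearly independent images in $\Kh(L)$.

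\textbf{The surfaces.}
Draw the arcs of an annular matching $a$ in the half $|w|\leq|z|$ of $\mathbb A$. Their preimage is a union $R_a$ of annuli in $V$, and $S_a$ is isotopic to $R_a$ with its interior pushed to earlier times. The surface $R_a$ meets a meridian disc in a crossingless matching $\tilde a$, the double cover of $a$. This satisfies $r(\tilde a)=\tilde a$, and it determines $a$.

Cut $R_a$ along the $n$ arcs of $b=\tilde a$. What remains is $n$ disjoint discs in $\R^3$, bounded by the unlink $\bar b\,Y\,b$. These discs induce the generator $\pm q_b$ of highest quantum degree. Gluing them back together is the saddle cobordism \eqref{saddles}. Hence $v_a$ is the image of $\pm q_{\tilde a}$, and the lemma follows.
\end{proof}

From now on $m$ is as in Lemma \ref{basis}. For $i\in\Z/n$, let $s_i$ be the loop of links which lifts the half twist exchanging $p_i$ and $p_{i+1}$ along the interval from $p_i$ to $p_{i+1}$. The next lemma is the form in which we need \cite[Section 7]{GLW}.

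\begin{lemma}[Half twists]
\label{swap}
On $\Kh(L)$ we have $(s_i)_*=\pm(1-\eta e_i)$.
\end{lemma}

\begin{proof}
The loop $s_i$ turns the annulus $\pi^{-1}[p_i,p_{i+1}]$ through half a turn about its core. Choose a diagram in which this annulus lies flat, so that its two edges are parallel. Then $s_i$ has the following movie. Create two crossings between the edges by a second Reidemeister move. Carry one of them once around the annulus by third Reidemeister moves. Cancel it against the other crossing, which has stayed in place.

Each of the two crossings has a parallel smoothing $I$ and a turnback smoothing $E$. The first move has two components \cite{BN}. One is $\pm$ the identity, to the smoothing $(I,I)$. The other is $\pm$ a saddle together with a birth, to $(E,E)$. The last move has the reverse components, and vanishes on $(I,E)$ and $(E,I)$.

The moves in between preserve the smoothing of the stationary crossing. In each of them the moving crossing passes entirely over or entirely under a strand. Such a move is represented by a chain map which is triangular with respect to the two smoothings of the moving crossing. Its diagonal entries are, up to sign, the maps of the corresponding isotopies of the smoothed diagrams. This is the construction in \cite[Section 4]{BN}, and the map of the move is unique up to sign and homotopy \cite{K3,BN}.

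The composite therefore has just two terms. The term through $(I,I)$ is $\pm1$. In the term through $(E,E)$ the two edges are joined into one long circle and a small circle is born. The small circle grows along the annulus while the long one shrinks and dies. A final saddle turns the new circle into two edges. This cobordism is isotopic to the preimage of $e_i$. By (C1),
\[
(s_i)_*=\pm(1+\varepsilon e_i)\quad\text{for some }\varepsilon=\pm1.
\]

Let $a$ be an annular matching which contains the cup of $e_i$. Then $v_a\neq0$ by Lemma \ref{basis}, and $e_iv_a=2\eta v_a$ by \eqref{tl}. So $\pm(1+2\varepsilon\eta)$ is an eigenvalue of $(s_i)_*$. An automorphism defined over $\Z$ cannot have the eigenvalue $\pm3$, and hence $\varepsilon=-\eta$.
\end{proof}

Let $E=\C^2$ now denote a vector space with basis $f_1,f_2$, and put
\[
Gf_1=f_1,\qquad Gf_2=f_1+f_2,\qquad\Omega=f_1\otimes f_2-f_2\otimes f_1.
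\]
For $i<n$, let $P_i$ be the operator on $E^{\otimes n}$ which exchanges the factors $i$ and $i+1$. Define $P_n$ by
\[
P_n(x_1\otimes x_2\otimes\dots\otimes x_{n-1}\otimes x_n)=Gx_n\otimes x_2\otimes\dots\otimes x_{n-1}\otimes G^{-1}x_1.
\]
Fix a point of $C$ between $p_n$ and $p_1$. The \emph{seam} is the vertical line over this point in $C\times[0,1]$, or the radial line through it in $\mathbb A$. Let $a_0$ be the annular matching which avoids the seam and joins $p_i$ to $p_{n+1-i}$ for $i=1,\dots,k$.

\begin{lemma}[A tensor model]
\label{model}
There is a linear map $\Phi\colon W\to E^{\otimes n}$ such that
\[
\Phi\circ(1-\eta e_i)=P_i\circ\Phi\quad\text{for all }i,
\]
and such that $\Phi(v_{a_0})$ is a non-zero multiple of $\Omega^{\otimes k}$, the $i$th copy of $\Omega$ being placed in the factors $i$ and $n+1-i$.
\end{lemma}

\begin{proof}
Orient the flat tangles on the cylinder downwards at the odd points and upwards at the even points. Place $E^*$ at the odd points and $E$ at the even points. To an oriented arc with algebraic intersection number $d$ with the seam, assign the tensor $G^d$. To a closed curve assign $\operatorname{tr}G^d=2$. This evaluation takes stacking of tangles to contraction of tensors.

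Identify $E^*$ with $E$ by the symplectic form, which is $G$--invariant. For $i<n$, the tangle $e_i$ evaluates on the factors $i$ and $i+1$ to an $SL_2$--equivariant operator of rank one and trace two. This operator is $1-P_i$. The cup and cap of $e_n$ cross the seam, which conjugates the corresponding operator by the action of $G$ on the last factor. So $e_n$ evaluates to $1-P_n$.

If $\eta=-1$, we modify the evaluation. Draw the cylinder as a round annulus in the plane, with arcs meeting its boundary at right angles. Multiply the value of each tangle by $\exp(\sqrt{-1}\,\vartheta/2)$, where $\vartheta$ is its total turning angle. This factor is invariant under isotopy and multiplicative under stacking. It equals $-1$ for $e_i$, and for every simple closed curve, essential or not.

For either sign of $\eta$, the tangle $e_i$ now has the value $\eta(1-P_i)$ and every closed curve has the value $2\eta$. By Lemma \ref{basis} we may define $\Phi(v_a)$ to be the value of $a$. Then \eqref{tl} says that $\Phi\circ e_i=\eta(1-P_i)\circ\Phi$, which is the required relation. The statement about $a_0$ is immediate from the definition.
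\end{proof}

\begin{proof}[Proof of Theorem \ref{jordan}]
A generic loop of configurations in $\mathbb A$ is homotopic to a product of the half twists $s_i^{\pm1}$ and a rotation of $C$. Indeed, one half twist occurs each time two points pass each other in the angular coordinate. The rotation is trivial when the total winding number of the points is zero. So $\omega$ is a word in the $s_i^{\pm1}$.

By (C1) and Lemmas \ref{swap} and \ref{model}, $\omega_*$ preserves $W$, and $\Phi$ intertwines $\pm\omega_*$ with the same word in the involutions $P_i$. That word moves the tensor factors along with the points. It applies $G$ or $G^{-1}$ to a factor whenever the corresponding point crosses the seam positively or negatively. Hence
\[
\Phi\circ\omega_*=\pm\,\Gamma\circ\Phi,\qquad\text{where}\quad\Gamma=(G^2)^{\otimes k}\otimes(G^{-2})^{\otimes k}.
\]
Since $\Omega$ is invariant under $G\otimes G$,
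\[
(G^{2j}\otimes G^{-2j})\,\Omega=(G^{4j}\otimes1)\,\Omega=\Omega-4j\,f_1\otimes f_1.
\]
It follows that $\Phi(\omega_*^{\,j}v_{a_0})$ is a non-zero multiple of
\[
(\Omega-4j\,f_1\otimes f_1)^{\otimes k}.
\]
This is a polynomial of degree $k$ in $j$. Its $k+1$ coefficients are linearly independent, because $\Omega$ and $f_1\otimes f_1$ are. By Vandermonde's determinant, any $k+1$ of its values are linearly independent. This proves the first assertion.

These values span a cyclic subspace of dimension $k+1$ for the unipotent operator $\Gamma$, which is a single Jordan block. It is a subquotient of $\Kh(L)$ under $\pm\omega_*$, and the second assertion follows.
\end{proof}


\section{Other 3--manifolds and surgery on tori}
\label{further}

The 3--torus is not an isolated exception.

\begin{proposition}
Let $Z$ be an extension of Khovanov homology. Then $Z(Y,\emptyset)$ is infinite-dimensional for $Y=S^1\times\Sigma_g$, $g\geq1$, and for some closed hyperbolic 3--manifold $Y$. If $Z$ is bigraded, this holds in a single bidegree.
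\end{proposition}

\begin{proof}
Suppose that a closed connected 3--manifold $Y$ embeds in $T^3\times(0,1)$ and separates the two ends. Then the identity of $Z(T^3,\emptyset)$ factors through $Z(Y,\emptyset)$, and Theorem \ref{main} applies. For $Y=S^1\times\Sigma_g$, add trivial handles to $T^2\times\{\frac12\}$ in $T^2\times(0,1)$ and take the product with a circle. Ruberman \cite{Ru} proved that for every closed oriented 3--manifold $Y_0$ there is a hyperbolic 3--manifold which separates the ends of $Y_0\times(0,1)$. Take $Y_0=T^3$.
\end{proof}

The pairs $(D,\Psi_j(\Sigma))$ in the proof of Theorem \ref{main} are obtained from $(D,\Sigma)$ by surgeries on one unknotted torus, with slopes in arithmetic progression. For such a family of surgeries, the formula of Morgan, Mrowka and Szab\'o \cite{MMS} makes suitable sums of Seiberg--Witten invariants affine functions of $j$. Any three of them then satisfy a universal linear relation. Khovanov homology has no relation of this kind, of any length.

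\begin{proposition}
For every finite set $J\subset\Z$ there is a union of annuli $\Sigma\subset D\setminus N$ such that the classes $[\Psi_j(\Sigma)]$, $j\in J$, are linearly independent in $\Kh(\partial\Sigma)$.
\end{proposition}

\begin{proof}
Take $\Sigma$ as in the proof of Theorem \ref{main}, with $k\geq|J|$, and apply Theorem \ref{jordan}.
\end{proof}

\begin{remark}
Passing to the deformation of Khovanov homology over $\K[h,t]$, in which $x^2=hx+t$, does not help. A $\K$--linear relation among classes of surfaces would survive setting $h=t=0$. So a bigraded extension of the deformed theory is also infinite-dimensional on $T^3$ in a single bidegree. Likewise, an extension of integral Khovanov homology assigns to $T^3$ a group of infinite rank.
\end{remark}

\begin{remark}
Our argument leaves two cases open. In characteristic $p$ the matrix $G$ has finite order, and we obtain no obstruction. Nor do we obtain one for a theory defined only on homology spheres. Theorem \ref{main} also says nothing against homology theories for links in a fixed 3--manifold $Y$ which are functorial only for surfaces in $Y\times[0,1]$.
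\end{remark}


\end{document}
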